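\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corx}[theoremx]{Corollary}
\newtheorem*{known}{Ntalampekos' Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Def}{Def}

\title{Gaskets, windows and conformal removability}
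\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the complement of a null sequence of disjoint Jordan domains, any two of which touch in finitely many points, is never conformally removable. In particular, the Apollonian gasket and all homeomorphic copies of the Sierpi\'nski gasket are non-removable. We then determine exactly which geometrically finite Kleinian groups have a conformally removable limit set. For these sets, conformal removability is a topological property and is equivalent to $W^{1,2}$-removability. The proofs have parallels with the scheme of skinning, bounded image and uniform contraction that Luo and Zhang developed for circle packings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A compact set $\Lambda\subseteq\hC$ is \emph{conformally removable} if every orientation-preserving homeomorphism of $\hC$ that is conformal on $\hC-\Lambda$ is a M\"obius transformation. It is \emph{Sobolev removable} if every continuous function on $\hC$ that lies in $W^{1,2}(\hC-\Lambda)$ lies in $W^{1,2}(\hC)$. Removability is what makes conformal weldings, matings and surgeries unique, so it is a basic property to decide for the fractals of conformal dynamics.

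Compact subsets of conformally removable sets are conformally removable. Sets of positive area are not, by the measurable Riemann mapping theorem. For sets of zero area, Sobolev removability implies conformal removability, by Weyl's lemma. The standard sufficient conditions \cite{Jon95, JS00} concern the boundary of a single domain. Much less is known when there are infinitely many complementary components. The main negative results are the following \cite{Nta19, Nta21}.

\begin{known}
The standard Sierpi\'nski gasket is not conformally removable. No subset of $\hC$ homeomorphic to the Sierpi\'nski carpet is conformally removable.
\end{known}

The statement for carpets is topological, while the proof for the gasket uses its Euclidean geometry. This left open the first part of the next question, which to our knowledge was unanswered even for the Apollonian gasket.

\begin{question}\label{q:main}
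Is every homeomorphic copy of the Sierpi\'nski gasket conformally non-removable?

Which geometrically finite Kleinian groups have a conformally removable limit set?
\end{question}

We answer both parts (see Corollary~\ref{cor:gasket} and Theorem~\ref{thm:klein}).

A point of comparison is the work of Luo and Zhang \cite{LZ23} on the rigidity of circle packings. They regard the passage to a sub-packing as a \emph{skinning map}, decide from the cylinders of an associated $3$-manifold whether its image is bounded, and obtain rigidity by iterating a uniform contraction. Our removability criterion takes a cue from this dichotomy, but we allow each disk to move by an arbitrary conformal map. The role of cylinders is then reversed:
\begin{itemize}
\item if domains touch only at finitely many points, the skinning map has dense image, and iteration produces exotic homeomorphisms;
\item if two domains are joined by a window, their relative position is bounded, and a uniform contraction spreads this bound through the limit set.
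\end{itemize}

\subsection{Thin packings}
Distances and areas on $\hC$ are spherical.

\begin{defn}
A \emph{thin packing} is a finite or countable collection $\cP$ of pairwise disjoint Jordan domains in $\hC$ such that
\begin{enumerate}
\item for each $\epsilon>0$, only finitely many members have diameter $\geq\epsilon$;
\item $\partial U\cap\partial V$ is finite for distinct $U,V\in\cP$.
\end{enumerate}
Its \emph{residual set} is $\Lambda(\cP):=\hC-\bigcup_{U\in\cP}U$.
\end{defn}
No regularity or self-similarity is assumed, and the contact graph need not be connected.

\begin{theoremx}\label{thm:nonrem}
The residual set of a thin packing is not conformally removable.
\end{theoremx}

\begin{corx}\label{cor:gasket}
None of the following sets is conformally removable:
\begin{enumerate}
\item a subset of $\hC$ homeomorphic to the Sierpi\'nski gasket;
\item the complement of three or more disjoint open round disks, for example the Apollonian gasket;
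\item a limit set or Julia set whose complementary components form a thin packing.
\end{enumerate}
\end{corx}

Theorem~\ref{thm:nonrem} comes from a stronger statement. Let $\Def(\cP)$ be the space of restrictions to $\bigcup_{U\in\cP}U$ of orientation-preserving homeomorphisms of $\hC$ that are conformal on every member of $\cP$, with the uniform topology. For $\cP_0\subseteq\cP$, we call the restriction $\Def(\cP)\to\Def(\cP_0)$ the \emph{skinning map}, in analogy with \cite[\S 3]{LZ23}.

\begin{theoremx}[Dense Image Theorem]\label{thm:dense}
Let $\cP$ be a thin packing and let $\cP_0\subseteq\cP$ be finite. Then the skinning map $\Def(\cP)\to\Def(\cP_0)$ has dense image. The approximating homeomorphisms can be chosen to send $\Lambda(\cP)$ to a set of positive area.
\end{theoremx}

\subsection{Removability of limit sets}
Our Kleinian groups are torsion-free. By Selberg's lemma, this does not restrict the limit sets of finitely generated groups. Let $\Gamma$ be a non-elementary finitely generated Kleinian group, with limit set $\Lambda$ and domain of discontinuity $\Omega\neq\emptyset$.

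\begin{defn}\label{defn:linked}
An equivalence relation on the set of components of $\Omega$ is \emph{saturated} if it is $\Gamma$-invariant and no non-elementary subgroup of $\Gamma$ preserves each of two different classes. The group $\Gamma$ is
\begin{itemize}
\item \emph{linked} if every saturated relation has only one class;
\item \emph{windowless} if $\Omega$ is disconnected and the stabilizers of any two distinct components have elementary intersection.
\end{itemize}
\end{defn}
Informally, one merges components whose stabilizers share a non-elementary subgroup, and repeats this with the resulting clusters. The group is linked if everything merges.

\begin{theoremx}\label{thm:klein}
Let $\Gamma$ be a non-elementary geometrically finite Kleinian group with $\Omega\neq\emptyset$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\Lambda$ is Sobolev removable.
\item $\Lambda$ is conformally removable.
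\item $\Lambda$ does not contain the residual set of a thin packing.
\item No finitely generated subgroup of $\Gamma$ is windowless.
\item $\Gamma$ is linked.
\end{enumerate}
\end{theoremx}

\begin{remark}
Condition (iii) is topological. Thus if a homeomorphism of $\hC$ takes one geometrically finite limit set to another, then both are removable or neither is. A group with an invariant component is linked, because the stabilizer of every component is non-elementary. So every geometrically finite function group has a removable limit set.
\end{remark}

\subsection{Kissing reflection groups}
For reflection groups the criterion is a finite algorithm. Let $\mathcal G$ be a connected finite simple plane graph with at least three vertices. Begin with the partition of its faces into singletons. Whenever two blocks have at least three vertices in common, replace them by their union. Here a vertex of a block is a vertex of one of its faces.

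\begin{corx}\label{cor:refl}
The group generated by reflections in a circle packing with nerve $\mathcal G$ has a conformally removable limit set if and only if this procedure ends with one block.
\end{corx}
For example, outerplanar graphs give removable limit sets, and $3$-connected graphs give non-removable ones. The tetrahedron gives the Apollonian gasket. After one of its edges is subdivided, the limit set becomes removable.

\subsection{Discussion on related work}
\subsubsection{Non-removable sets}
Theorem~\ref{thm:nonrem} contains both parts of Ntalampekos' theorem and does not use either. The proof in \cite{Nta19} collapses the complementary triangles to tripods, builds a metric sphere, and uniformizes it. Our star-shaped domains are descendants of those tripods. Reaching a small boundary set by thin tentacles is an idea from Bishop's work on flexible curves and conformal interpolation \cite{Bis94, Bis06}. Spreading a large motion over many layers, so that no small set is stretched, is modeled on Bing's shrinking arguments (see \cite{Dav86}). For $p>2$, the Sierpi\'nski and Apollonian gaskets are removable for $W^{1,p}$ \cite{Nta20}.

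\subsubsection{Removable limit sets}
McMullen \cite{McM98} determined which components of $\Omega$ are John domains, and boundaries of John domains are removable \cite{Jon95}. Lyubich, Merenkov, Mukherjee and Ntalampekos \cite{LMMN25} proved removability for necklace reflection groups. Luo, Mj and Mukherjee \cite{LMM26} recently proved it for geometrically finite Bers boundary groups, by comparison with Basilica Julia sets. In these results the removable set is the boundary of one component. Theorem~\ref{thm:klein} also covers limit sets with buried points. That large contact sets between components can force removability was shown for SLE by Kavvadias, Miller and Schoug \cite{KMS23}.

\subsubsection{Contraction and amenability}
The contraction iterated in \cite{LZ23} is due to McMullen \cite{McM90}, and comes from non-amenability \cite{McM89}. Ours has the same origin, in the linear form of Kesten's theorem \cite{Kes59}. Propagating an $\ell^2$ bound through subgroups with non-amenable intersection is a familiar device in $\ell^2$-cohomology (cf.\ \cite{PT11}). The relation between touching components and the characteristic submanifold is studied in \cite{Wal14}.

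\subsection{Methods and outline}
In contrast with those of \cite{LZ23}, our deformation spaces are infinite-dimensional.

In \S\ref{sec:one}, we change the conformal structure of one member of a thin packing without creating new large members. In \S\ref{sec:iter}, we iterate this along an exhaustion by finite sub-packings and prove Theorems~\ref{thm:nonrem} and~\ref{thm:dense}. In \S\ref{sec:bit}, we prove a bounded image theorem for linked groups and deduce removability. In \S\ref{sec:windows}, we cut the Kleinian manifold along disks and annuli to show that one of the two mechanisms always applies.

\section{Deforming one domain}\label{sec:one}
The goal of this section is the following proposition.

\begin{prop}\label{prop:one}
Let $\cP$ be a thin packing, let $U\in\cP$, and let $\phi:\overline\D\to\overline U$ be an orientation-preserving homeomorphism. Let $Z\subseteq\hC-U$ be a closed set with $Z\cap\partial U$ finite. For any $K>1$ and $\epsilon>0$, there is an orientation-preserving homeomorphism $g$ of $\hC$ such that
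\begin{enumerate}
\item $g$ is the identity on $Z$;
\item $g\circ\phi$ is $K$-quasiconformal on $\D$, and $g(U)$ has area $<\epsilon$;
\item each $D\in\cP-\{U\}$ is either fixed pointwise or satisfies $\diam g(D)<\epsilon$.
\end{enumerate}
\end{prop}
The difficulty is (3). We construct $g$ on $U$ in \S\ref{ss:star}, and outside $U$ in \S\ref{ss:layers}.

\subsection{Star maps}\label{ss:star}
Write $\T=\partial\D$. A \emph{star map} is a topological embedding $f:\overline\D\to\overline\D$ whose boundary values have the form
$$f(\zeta)=m(\zeta)\tau(\zeta),\qquad \zeta\in\T,$$
where $m:\T\to(0,1]$ is continuous and $\tau$ is an orientation-preserving homeomorphism of $\T$. We call $m$ the \emph{height} and $\tau$ the \emph{angle} of $f$. The image $f(\D)$ is the Jordan domain
$$\Delta_\rho:=\{r\zeta:\zeta\in\T,\ 0\leq r<\rho(\zeta)\},\qquad \rho=m\circ\tau^{-1}.$$

Fix an orientation-preserving homeomorphism $\phi$ of $\overline\D$, a finite set $E\subseteq\T$, and constants $K>1$ and $0<\delta<1$. A star map $f$ is \emph{admissible} if
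\begin{itemize}
\item $f\circ\phi$ is quasiconformal on $\D$ with maximal dilatation $<K$;
\item $\tau$ fixes $E$ pointwise and moves every point by an angle $<\delta$;
\item $f(\D)$ has area $<\delta$.
\end{itemize}

\begin{lem}\label{lem:start}
There are admissible star maps of arbitrarily small height.
\end{lem}
\begin{proof}
Choose a smooth diffeomorphism $e^{i\theta}\mapsto e^{i(\theta+b(\theta))}$ of $\T$ that is within angle $<\delta$ of $\phi$ and agrees with $\phi$ on $\phi^{-1}(E)$. Since $b$ is smooth and periodic, there is a holomorphic function $w$ on $\D$, continuous on $\overline\D$, with $\operatorname{Re}w(e^{i\theta})=b(\theta)$. For $c>0$, put $F(z)=cz\,e^{iw(z)}$. Then $\arg F(e^{i\theta})=\theta+b(\theta)$. So $F$ is injective on $\T$, and hence on $\overline\D$ by the argument principle. Take $f=F\circ\phi^{-1}$ with $c$ small.
\end{proof}

The next lemma raises the height over a countable set and changes it very little elsewhere.

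\begin{lem}\label{lem:raise}
Let $f$ be admissible with height $m$. Let $C\subseteq\T$ be countable and compact, let $V\supseteq C$ be open in $\T$, and let $0<c\leq1$ and $\eta>0$. There is an admissible star map whose height $m^*$ satisfies
\begin{enumerate}
\item $m-\eta<m^*<\max\{m,c\}+\eta$ on $\T$;
\item $m^*<m+\eta$ on $\T-V$;
\item $m^*>c-\eta$ on $C$, and even $m^*\geq c$ on $C$ if $C$ is finite.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose first that $C$ is finite. Let $\tau$ be the angle of $f$, and let $f(\D)=\Delta_\rho$. Choose continuous functions $\chi_n:\T\to[0,1]$ that equal $1$ on $\tau(C)$ and are supported on arcs shrinking to the points of $\tau(C)$. Put $\rho_n=\max\{\rho,c\chi_n\}$. Let
$$R:\overline\D\to\overline{\Delta_\rho},\qquad R_n:\overline\D\to\overline{\Delta_{\rho_n}}$$
be the Riemann maps that fix $0$ with positive derivative. Let $\pi_n:\partial\Delta_\rho\to\partial\Delta_{\rho_n}$ be the radial projection.

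We claim that the circle homeomorphisms $\sigma_n=R_n^{-1}\circ\pi_n\circ R$ converge uniformly to the identity. The maps $S_n=R_n^{-1}\circ R$ converge to the identity on $\D$, by the Carath\'eodory kernel theorem. They agree with $\sigma_n$ on $\T-J_n$, where $J_n$ is a union of closed arcs shrinking to a finite set $J$. By reflection, $S_n$ extends to a univalent map on $\hC-J_n$ fixing $0$ and $\infty$. Since $S_n'(0)\to1$, these extensions form a normal family. So they converge to the identity locally uniformly on $\hC-J$. The claim follows because each $\sigma_n$ preserves the cyclic order.

By the claim, there are diffeomorphisms $\beta_n$ of $\overline\D$, converging to the identity in $C^1$, that agree with $\sigma_n$ on the finite set $R^{-1}(f(E\cup C))$. Consider the star maps
$$f_n=R_n\circ\beta_n\circ R^{-1}\circ f .$$
On $\T$ we have $\pi_n^{-1}\circ f_n=R\circ\sigma_n^{-1}\circ\beta_n\circ R^{-1}\circ f$. Hence the angles $\tau_n$ of $f_n$ converge uniformly to $\tau$, and equal $\tau$ on $E\cup C$. The dilatation of $\beta_n$ tends to $1$, and the area of $\Delta_{\rho_n}$ tends to that of $\Delta_\rho$. So $f_n$ is admissible for large $n$. Its height is
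$$\max\{\rho\circ\tau_n,\ c\,\chi_n\circ\tau_n\}.$$
The first entry converges uniformly to $m$. The second equals $c$ on $C$, and vanishes off $V$ for large $n$. This proves the finite case.

In general we use transfinite induction on the Cantor--Bendixson rank of $C$. The last non-empty derived set $C'$ of $C$ is finite. Apply the finite case to $C'$, with $\eta/2$ in place of $\eta$. The new height exceeds $c-\eta/2$ on an open set $V'\supseteq C'$. The compact set $C-V'$ is empty or has smaller rank. Applying the inductive hypothesis to it, again with $\eta/2$, gives (1)--(3).
\end{proof}

\subsection{Layers}\label{ss:layers}
We now build the height in many small steps. The steps are arranged so that no member of the packing feels more than two of them.

\begin{proof}[Proof of Proposition~\ref{prop:one}]
By the theorems of Riemann, Carath\'eodory and Schoenflies, some homeomorphism of $\hC$ maps $U$ conformally onto $\D$. Its inverse is uniformly continuous, and takes subsets of $\D$ of small area to sets of small area. So we may assume that $U=\D$. Put $\A=\hC-\D$.

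Fix a small $\delta>0$. Enlarge $Z$ by adding $\{|z|\geq2\}\cup\{\infty\}$ and the closures of the finitely many members $D\neq U$ of diameter $\geq\delta$. The set $E=Z\cap\T$ is still finite. We use $\phi,E,K,\delta$ to define admissibility. Fix an integer $n>1/\delta$, and put $\eta=1/n^2$. In the rest of the proof, a \emph{tile} is the closure of a member of $\cP-\{U\}$.

\subsubsection*{Step 1: combinatorial neighborhoods of $Z$}
Call a subset of $\A$ \emph{radial} if, with each point $z$, it contains the ray $\{rz:1\leq r\leq\infty\}$. The smallest radial set containing a compact set is compact, and has the same intersection with $\T$. Every neighborhood in $\A$ of a compact radial set contains an open radial neighborhood.

Let $Z_n$ be the smallest radial set containing $Z$. Going downwards, let $Z_{j-1}$ be the smallest radial set containing $Z_j$ and all tiles that meet $Z_j$. The sets $Z_0\supseteq\dots\supseteq Z_n$ are compact, because the diameters of the tiles tend to $0$. Each tile meets $\T$ in a finite set. Therefore each $Z_j\cap\T$ is countable, and $Z_n\cap\T=E$.

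\subsubsection*{Step 2: the star map}
We construct admissible maps $f_j$ with heights $m_j$, and relatively open radial sets $O_j\supseteq Z_j$ in $\A$. Put $O_0=\A$, and choose $f_0$ with $m_0<1/n$ by Lemma~\ref{lem:start}.

Suppose $f_{j-1}$ and $O_{j-1}$ are given, where $1\leq j\leq n$. There is an open neighborhood $O_j'$ of $Z_j$ in $\A$ with $\overline{O_j'}\subseteq O_{j-1}$ such that
\begin{equation}\label{eq:tile}
\text{every tile that meets $O_j'$ is contained in $O_{j-1}$.}
\end{equation}
Indeed, small tiles close to $Z_j$ lie in $O_{j-1}$. Each of the finitely many other tiles either has positive distance from $Z_j$, or meets $Z_j$ and so lies in $Z_{j-1}\subseteq O_{j-1}$.

Let $f_j$ be given by Lemma~\ref{lem:raise}, applied to $f_{j-1}$ with $C=Z_j\cap\T$, $V=O_j'\cap\T$ and $c=j/n$. Then choose an open radial set $O_j$ with $Z_j\subseteq O_j\subseteq O_j'$ such that $m_j>j/n-\eta$ on $O_j\cap\T$.

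Let $f=f_n$, with height $m$ and angle $\tau$. In the last step $C=E$ is finite, so $m=1$ on $E$. Define the \emph{level} of $z\in\A$ by $\ell(z)=\max\{j:z\in O_j\}$. By \eqref{eq:tile}, the level varies by at most $1$ on each tile.

If $\zeta\in\T$ has level $j$, then it lies in $O_j$ and in no $O_i'$ with $i\geq j+2$. The errors in Lemma~\ref{lem:raise} add up to at most $n\eta=1/n$. Hence
\begin{equation}\label{eq:height}
\frac{\ell(\zeta)-1}{n}\leq m(\zeta)\leq\frac{\ell(\zeta)+2}{n}\qquad\text{for }\zeta\in\T .
\end{equation}

\subsubsection*{Step 3: extending the height}
For $1\leq j\leq n$, choose a continuous function $\xi_j:\A\to[0,1]$ that vanishes off $O_j$ and equals $1$ on $\overline{O_{j+1}}$ (on $Z_n$ if $j=n$). Since $O_j$ is radial, we may replace $\xi_j$ by its running maximum along rays. So we assume that $\xi_j$ is non-decreasing along rays. The function $t_0=\frac1n\sum_j\xi_j$ equals $1$ on $Z$ and satisfies $(\ell-1)/n\leq t_0\leq\ell/n$. Thus it varies by at most $2/n$ on each tile, and $|m-t_0|\leq3/n$ on $\T$ by \eqref{eq:height}.

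Using Euclidean distance, put $\lambda(\zeta)=\min\{\delta',\frac12\dist(\zeta,Z)\}$, and consider the pinched collar
$$B=\{r\zeta:\zeta\in\T,\ 1\leq r\leq1+\lambda(\zeta)\}.$$
It meets $Z$ exactly in $E$. We take $0<\delta'<\delta$ so small that $t_0(r\zeta)-t_0(\zeta)\leq1/n$ on $B$. Define $t=1$ on the rays over $E$, and elsewhere put
$$t(r\zeta)=m(\zeta)+\min\Big\{1,\frac{r-1}{\lambda(\zeta)}\Big\}\cdot\max\{t_0(r\zeta)-m(\zeta),0\}.$$
Since $m(\zeta)\leq t(r\zeta)\leq1$ and $m=1$ on $E$, the function $t$ is continuous on $\A$. It is positive and non-decreasing along rays. It equals $m$ on $\T$ and $1$ on $Z$.

Moreover $|t-t_0|\leq4/n$. Indeed, $t(r\zeta)\leq\max\{m(\zeta),t_0(r\zeta)\}\leq t_0(r\zeta)+3/n$ everywhere. Off $B$ we have $t\geq t_0$, and on $B$ we have $t(r\zeta)\geq m(\zeta)\geq t_0(r\zeta)-4/n$. Consequently,
\begin{equation}\label{eq:osc}
t\text{ varies by at most }10/n<10\delta\text{ on each tile.}
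\end{equation}
The map $Q(z)=t(z)z$ is a homeomorphism from $\A$ onto $\hC-\Delta_m$, and is the identity on $Z$.

\subsubsection*{Step 4: extending the angle}
Let $\tau_s$, $0\leq s\leq1$, interpolate linearly in the argument from $\tau_0=\tau$ to $\tau_1=\mathrm{id}$. Each $\tau_s$ is a homeomorphism fixing $E$. Define $T(r\zeta)=r\tau(\zeta)$ on $\overline\D$, and
$$T\big((1+s\lambda(\zeta))\zeta\big)=\big(1+s\lambda(\tau_s(\zeta))\big)\tau_s(\zeta)$$
on $B$. Let $T$ be the identity elsewhere. Then $T$ is a homeomorphism of $\hC$ that is the identity on $Z$, and $|T(z)-z|\leq3\delta$.

On $\T$ we have $T\circ Q=m\tau=f$. So we obtain a homeomorphism of $\hC$ by setting $g=f$ on $\overline\D$ and $g=T\circ Q$ on $\A$. It satisfies (1), and it satisfies (2) if $\delta<\epsilon$. A tile not contained in $Z$ has diameter $<\delta$ and meets $\{|z|<2\}$. By \eqref{eq:osc}, its image under $g$ has diameter $O(\delta)$, with an absolute constant. This gives (3) for small $\delta$.
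\end{proof}

\section{Iteration and the dense image theorem}\label{sec:iter}
In this section we apply Proposition~\ref{prop:one} to all members of a packing, one finite generation at a time. Both the maps and their inverses converge exponentially fast.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $h_0$ be an orientation-preserving homeomorphism of $\hC$ that is conformal on the members of $\cP_0$. Fix $K>1$ and put $\epsilon_k=2^{2-k}$. We construct finite sets $\cP_0\subseteq\cP_1\subseteq\dots\subseteq\cP$ and homeomorphisms $h_k$ such that
\begin{enumerate}[label=(\alph*)]
\item $h_k$ is $K$-quasiconformal on each member of $\cP_k$, and $h_{k+1}=h_k$ there;
\item $\diam U<\epsilon_k$ and $\diam h_k(U)<\epsilon_k$ for all $U\in\cP-\cP_k$;
\item $h_{k+1}$ is within $\epsilon_k$ of $h_k$, and $h_{k+1}^{-1}$ is within $\epsilon_k$ of $h_k^{-1}$.
\end{enumerate}
Note that (b) holds for $k=0$, since $\epsilon_0>\pi$.

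Given $h_k$ and $\cP_k$, obtain $\cP_{k+1}$ by adding the finitely many $U$ for which $U$ or $h_k(U)$ has diameter $\geq\epsilon_{k+1}$. For $U\in\cP_{k+1}-\cP_k$ and $r>0$, put
$$N_U=\{z:\dist(z,U)<r,\ \dist(z,U)<\dist(z,U')\text{ for all }U'\in\cP_{k+1}-\{U\}\}.$$
These open sets are pairwise disjoint. The set $N_U$ contains $U$ and all but finitely many points of $\partial U$, and it misses the other members of $\cP_{k+1}$. By (b), we can choose $r$ so that all the sets $N_U$ and $h_k(N_U)$ have diameter $<\epsilon_k$.

Treat the members $U\in\cP_{k+1}-\cP_k$ one after another. For each of them, apply Proposition~\ref{prop:one} to the current image of $\cP$, which is again a thin packing, with
$$\phi=h_k\circ R_U,\qquad Z=\hC-h_k(N_U),\qquad \epsilon\leq\epsilon_{k+1}.$$
Here $R_U:\overline\D\to\overline U$ is a Riemann map. Postcompose the current map with the resulting homeomorphism. These homeomorphisms are supported in the disjoint sets $h_k(N_U)$, so none of them disturbs another member of $\cP_{k+1}$. Let $h_{k+1}$ be the final map.

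Properties (a) and (b) follow from Proposition~\ref{prop:one}. The maps $h_{k+1}$ and $h_k$ agree off $\bigcup N_U$, and $h_{k+1}(N_U)=h_k(N_U)$ for each $U$. This gives both halves of (c).

By (c), the maps $h_k$ and $h_k^{-1}$ converge uniformly. So $h_\infty=\lim h_k$ is a homeomorphism. By (b), the sets $\cP_k$ exhaust $\cP$. Thus $h_\infty$ is $K$-quasiconformal on every member of $\cP$, and it equals $h_0$ on the members of $\cP_0$.

The closures of finitely many members of a thin packing cannot cover $\hC$. Hence the complement of $\bigcup_{U\in\cP_0}h_0(U)$ has area $a>0$. By Proposition~\ref{prop:one}(2), we can arrange that the images of all other members have total area $<a$. Then $h_\infty(\Lambda(\cP))$ has positive area.

Let $\psi$ be the quasiconformal map fixing $0,1,\infty$ whose Beltrami coefficient is that of $h_\infty^{-1}$ on $\bigcup_Uh_\infty(U)$, and is zero elsewhere. The homeomorphism $H=\psi\circ h_\infty$ is conformal on every member of $\cP$, and $H(\Lambda(\cP))$ has positive area. Since $\psi$ is $K$-quasiconformal, it tends uniformly to the identity as $K\to1$. So $H$ approximates $h_0$ on the members of $\cP_0$.
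\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonrem}]
We may assume that $\Lambda(\cP)$ has zero area. Theorem~\ref{thm:dense} gives a homeomorphism, conformal off $\Lambda(\cP)$, that sends it to a set of positive area. Such a map is not M\"obius.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gasket}]
Only (1) needs an argument, since the embedding is arbitrary. In the standard gasket, the three vertices of a cell are joined to the three vertices of its parent cell by disjoint, possibly degenerate, arcs along the sides of the parent. By induction, they are joined to the three outer corners by disjoint arcs. It follows that the gasket has no cut point, and that after two points are removed, each remaining component contains an outer corner.

Let $S\subseteq\hC$ be homeomorphic to the gasket. It is a locally connected continuum without cut points. So its complementary components are Jordan domains whose diameters tend to $0$ \cite[Chapter VI]{Why42}. Suppose two of them, $U$ and $V$, have four common boundary points. Join a point of $U$ to a point of $V$ by four arcs with disjoint interiors, each meeting $S$ only at one of these four points. The arcs cut $\hC$ into four open disks. Each disk meets $S$, and its boundary meets $S$ in two points. So each contains an outer corner, which is impossible. Thus $S$ is the residual set of a thin packing.
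\end{proof}

\section{Contraction and the bounded image theorem}\label{sec:bit}
In this section we prove that linked groups have Sobolev removable limit sets. Let $\Gamma$ be as in Theorem~\ref{thm:klein}. We bound the relative values of a function on different components in \S\ref{ss:contr}, and integrate by parts in \S\ref{ss:stokes}.

Fix a continuous function $u:\hC\to\R$ that lies in $W^{1,2}(\Omega)$. We may assume that $u$ is smooth on $\Omega$. Indeed, mollification with a partition of unity changes $u$ by an element of $W^{1,2}_0(\Omega)$ that tends to $0$ at $\Lambda$, and such a function extends by zero to an element of $W^{1,2}(\hC)$.

\subsection{Iterating the averaging operator}\label{ss:contr}
A \emph{probe} in a component $U$ of $\Omega$ is a smooth probability measure $\mu$ with compact support in $U$. We think of the functions $u\circ g$, $g\in\Gamma$, as the renormalizations of $u$, and record their values on $U$ by
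$$u_\mu:\Gamma\to\R,\qquad u_\mu(g)=\int u\circ g\,d\mu .$$
Note that $u_\mu(gh)=u_{h_*\mu}(g)$.

Let $W\Subset U$ be a smoothly bounded domain containing the support of $\mu$. By the Poincar\'e inequality and the conformal invariance of energy,
\begin{equation}\label{eq:poincare}
\|u\circ g-u_\mu(g)\|_{W^{1,2}(W)}\leq C(W,\mu)\,\|\nabla u\|_{L^2(gW)}.
\end{equation}
The sets $gW$ have bounded overlap, so the right side belongs to $\ell^2(\Gamma)$. In particular, $u_\mu-u_\nu\in\ell^2(\Gamma)$ for any two probes in the same component.

\begin{theorem}[Bounded Image Theorem]\label{thm:bit}
If $\Gamma$ is linked, then $u_\mu-u_\nu\in\ell^2(\Gamma)$ for probes $\mu,\nu$ in any two components of $\Omega$.
\end{theorem}
\begin{proof}
Write $U\approx V$ if $u_\mu-u_\nu\in\ell^2(\Gamma)$ for probes $\mu$ in $U$ and $\nu$ in $V$. By the above, this does not depend on the probes. It is an equivalence relation, and it is $\Gamma$-invariant because right translations preserve $\ell^2(\Gamma)$. It suffices to show that it is saturated.

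Suppose a non-elementary subgroup preserves the class of $U$ and the class of $V$. It contains a free group on two generators $h_1,h_2$. Define
$$(Pw)(g)=\tfrac14\big(w(gh_1)+w(gh_1^{-1})+w(gh_2)+w(gh_2^{-1})\big).$$
By Kesten's theorem \cite{Kes59}, applied on each coset of the free group, $P$ has norm $\sqrt3/2<1$ on $\ell^2(\Gamma)$. It has norm $1$ on $\ell^\infty(\Gamma)$. Approximating by finitely supported functions, we see that $P^nw\to0$ uniformly whenever $w$ vanishes at infinity.

Take $w=u_\mu-u_\nu$. Since $h_i^{\pm1}U\approx U$ and $h_i^{\pm1}V\approx V$, we have $w-Pw\in\ell^2(\Gamma)$. For a compact set $C\subseteq\Omega$, the diameter of $gC$ tends to $0$ as $g$ leaves finite sets. Since $u$ is continuous on the whole sphere, $w$ vanishes at infinity. Therefore
$$w=\sum_{n\geq0}P^n(w-Pw).$$
The series converges geometrically in $\ell^2(\Gamma)$, so $U\approx V$.
\end{proof}

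\subsection{Integration by parts}\label{ss:stokes}
We view $X=\Hyp^3\cup\Omega$ as a subset of the closed unit ball. We use the following standard facts (see \cite{Ahl66, Bow93}).
\begin{itemize}
\item The limit set has zero area.
\item For compact $C\subseteq X$, the numbers $r_g=\sup_C|g'|$ are square-summable. Indeed, $r_g$ is comparable to $|g'|$ on a fixed small disk in $\Omega$, and the translates of this disk have finite total area.
\item The Kleinian manifold $\Gamma\backslash X$ is the union of a compact set and finitely many standard cusp ends. These lift to disjoint regions $X_p\subseteq X$, one for each parabolic fixed point $p$, whose diameters tend to $0$. In the closed upper half-space with $p=\infty$, we have $X_p=\{x:\dist(x,L_p)>c_p\}$. Here the distance is Euclidean, and $L_p$ is $\R$ or $\C$ according to the rank.
\end{itemize}

\begin{prop}\label{prop:sob}
If $\Gamma$ is linked, then $\Lambda$ is Sobolev removable.
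\end{prop}
\begin{proof}
Let $\omega$ be a smooth $1$-form on the closed ball. We will show that
\begin{equation}\label{eq:goal}
\int_\Omega d(u\omega)=0.
\end{equation}
Since $\Lambda$ has zero area, this says that the distributional differential of $u$ is the $L^2$ form $du|_\Omega$, as required.

\subsubsection*{Step 1: extending $u$ to $X$}
Fix a probe $\mu$ and put $a=u_\mu$. Lift a smooth collar of the boundary of $\Gamma\backslash X$ to $X$, and let $\pi$ be the equivariant projection of the collar to $\Omega$. Let $\kappa:X\to[0,1]$ be a smooth invariant function supported in the collar and equal to $1$ on $\Omega$. Choose a smooth function $\chi\geq0$ on $X$ whose translates $\chi\circ h^{-1}$ form a locally finite partition of unity. The function
$$v=\kappa\cdot(u\circ\pi)+(1-\kappa)\sum_{h\in\Gamma}a(h)\,\chi\circ h^{-1}$$
is smooth and bounded, and equals $u$ on $\Omega$. For $g\in\Gamma$,
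$$v\circ g-a(g)=\kappa\cdot\big(u\circ g\circ\pi-a(g)\big)+(1-\kappa)\sum_{h\in\Gamma}\big(a(gh)-a(g)\big)\,\chi\circ h^{-1}.$$
On a compact set $C\subseteq X$, this involves only finitely many $h$, and only a compact subset of $\Omega$. By \eqref{eq:poincare} and Theorem~\ref{thm:bit}, the numbers $e_g=\int_C|d(v\circ g)|$ are square-summable.

Put $\theta=d(v\omega)=dv\wedge\omega+v\,d\omega$. On $C$ we have $|g^*\omega|=O(r_g)$ and $|g^*d\omega|=O(r_g^2)$. Hence
\begin{equation}\label{eq:sum}
\sum_{g\in\Gamma}\int_C|g^*\theta|\leq\text{const}\cdot\sum_{g\in\Gamma}(e_gr_g+r_g^2)<\infty .
\end{equation}

\subsubsection*{Step 2: the compact part}
Choose equivariantly smooth functions $\psi_p:X\to[0,1]$ such that $\psi_p$ depends only on $\dist(x,L_p)$, vanishes where this distance is $\leq c_p+1$, and equals $1$ where it is $\geq c_p+2$. Then $\psi=1-\sum_p\psi_p$ is invariant, and $\psi\chi$ has compact support in $X$. Apply Stokes' theorem to $((\psi\chi)\circ g^{-1})\,\theta$, and sum over $g$. The form $\theta$ is closed, and is integrable on $\Omega$. Together with \eqref{eq:sum}, this shows that $d\psi\wedge\theta$ is integrable on $X$ and that
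\begin{equation}\label{eq:thick}
\int_\Omega\psi\,\theta=\int_Xd\psi\wedge\theta .
\end{equation}

\subsubsection*{Step 3: the cusps}
Fix $p$ and use half-space coordinates with $p=\infty$. There $|\omega|=O(|x|^{-2})$. Let $\eta_R$ be a cutoff function equal to $1$ for $|x|\leq R$ and to $0$ for $|x|\geq2R$, with $|d\eta_R|=O(1/R)$. Put
$$\theta_R=d(\eta_Rv\omega)=\eta_R\theta+v\,d\eta_R\wedge\omega .$$
The form $\psi_p\theta_R$ has compact support in $X$, so $\int_\Omega\psi_p\theta_R=\int_Xd\psi_p\wedge\theta_R$. The second term of $\theta_R$ is $O(R^{-3})$. In each of the two integrals, it contributes only on a set of measure $O(R^2)$. Letting $R\to\infty$, dominated convergence gives
\begin{equation}\label{eq:cusp}
\int_\Omega\psi_p\,\theta=\int_Xd\psi_p\wedge\theta .
\end{equation}
The $\psi_p$ have disjoint supports, and $\psi+\sum_p\psi_p=1$. So adding \eqref{eq:cusp} over all $p$ to \eqref{eq:thick} yields \eqref{eq:goal}.
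\end{proof}

\section{Windows and the classification}\label{sec:windows}
In this section we finish the proof of Theorem~\ref{thm:klein}. We find thin packings in windowless groups in \S\ref{ss:pack}, and windowless subgroups of non-linked groups in \S\ref{ss:cut}. Reflection groups are treated in \S\ref{ss:refl}.

\subsection{Windowless groups}\label{ss:pack}
We use the following results of Maskit \cite{Mas74}. Let $G$ be a non-elementary finitely generated Kleinian group, and let $U\neq V$ be components of $\Omega(G)$ with stabilizers $G_U,G_V$.
\begin{itemize}
\item We have $\partial U\cap\partial V=\Lambda(G_U\cap G_V)$.
\item Every component of $\hC-\overline V$ is a Jordan domain. (It is a component of the function group $G_V$ other than $V$, so its stabilizer in $G_V$ is quasi-Fuchsian.)
\item The diameters of the components of $\Omega(G)$ tend to $0$.
\end{itemize}

\begin{lem}\label{lem:pack}
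If $G$ is windowless, then $\Lambda(G)$ contains the residual set of a thin packing.
\end{lem}
\begin{proof}
Fix a component $U$ of $\Omega(G)$ and a component $W$ of $\hC-\overline U$. Put $D=\hC-\overline W$. This is a Jordan domain containing $U$, with $\partial D\subseteq\partial U$. For each component $V\subseteq W$ of $\Omega(G)$, let $W_V$ be the component of $\hC-\overline V$ that contains $D$. Put $D_V=\hC-\overline{W_V}$. Then $D_V$ is a Jordan domain that contains $V$ and misses $D$, and $\partial D_V\subseteq\partial V$. In particular, the diameters of the $D_V$ tend to $0$.

Any two of these domains are nested or disjoint. Indeed, if $V'\subseteq D_V$, then $W_V$ misses $\overline{V'}$, so $W_V\subseteq W_{V'}$ and $D_{V'}\subseteq D_V$. The case $V\subseteq D_{V'}$ is symmetric. Otherwise $V'\subseteq W_V$ and $V\subseteq W_{V'}$. Then $D_V$ misses $\overline{V'}$ and contains $V$, so it lies in $W_{V'}$.

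Since the diameters tend to $0$, each $D_V$ lies in a maximal one. The maximal ones and $D$ are disjoint and cover $\Omega(G)$. Their boundaries lie in the boundaries of distinct components. As $G$ is windowless, any two of them meet in at most two points.
\end{proof}

\subsection{Cutting along disks and annuli}\label{ss:cut}
Let $\Gamma$ be as in Theorem~\ref{thm:klein}, and put $M=\Gamma\backslash X$. Consider a finite family of disjoint, compact, properly embedded compressing disks and incompressible annuli in $M$. We call their lifts to $X$ \emph{walls}. Each wall separates $X$. The closure in $X$ of a component of the complement of the walls is a \emph{chamber}.

Let $Y$ be a chamber with stabilizer $G$, and put $\Sigma=Y\cap\Omega$. Let $A$ be a wall of $Y$. Its closure $\overline A$ in the closed ball is obtained by adding the fixed points of its stabilizer, if the latter is non-trivial. So $\overline A\cap\hC$ is connected. Each point of $\hC-\overline A$ has a half-ball neighborhood that lies on one side of $A$. Let $B_A$ be the open set of points of $\hC-\overline A$ on the side away from $Y$.

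\begin{lem}\label{lem:chamber}
The set $\Omega(G)$ is the disjoint union of $\Sigma$ and the sets $B_A$, where $A$ runs over the walls of $Y$. The surface $G\backslash\Omega(G)$ is obtained from $G\backslash\Sigma$ by attaching disks, punctured disks and annuli along its boundary curves.
\end{lem}
\begin{proof}
The sets $B_A$ are pairwise disjoint and miss the closure $\overline Y$ of $Y$ in the closed ball. Since $\Lambda(G)\subseteq\overline Y$, they lie in $\Omega(G)$. So does $\Sigma$.

Conversely, $G\backslash Y$ is the union of a compact set and finitely many standard cusp ends. Hence $\overline Y\cap\hC\subseteq\Sigma\cup\Lambda(G)$. A point of $\hC-\overline Y$ has a half-ball neighborhood that misses $Y$. This neighborhood lies beyond a single wall $A$, so the point is in $B_A$.

Finally, each component of $B_A$ is simply connected, because $\overline A\cap\hC$ is connected. It is adjacent to $\Sigma$. Its stabilizer in $G$ preserves $A$, and so is trivial or cyclic. This gives the last statement.
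\end{proof}

The next lemma supplies the annuli.

\begin{lem}\label{lem:window}
Suppose that all components of $\Omega$ are simply connected, and that a non-elementary subgroup preserves two distinct components $U$ and $V$. Then $M$ contains a compact $\pi_1$-injective $I$-bundle $\mathcal W$ over a surface of negative Euler characteristic, such that $\mathcal W\cap\partial M$ is the associated $\partial I$-bundle and the frontier of $\mathcal W$ consists of incompressible annuli.
\end{lem}
\begin{proof}
Remove the cusp ends from $M$ to get a compact irreducible manifold $N$. The surface $S=N\cap\partial M$ is incompressible. The characteristic pair theorem \cite{JS79, Joh79} gives a submanifold of $N$ with incompressible frontier, meeting $\partial N$ only in the interior of $S$, with the following properties. Each component is either Seifert fibered, or an $I$-bundle that meets $\partial N$ in its $\partial I$-bundle. Moreover, let $F$ be a compact surface with non-abelian fundamental group. Then any $\pi_1$-injective map $(F\times I,F\times\partial I)\to(N,S)$ that is not homotopic into $S$, as a map of pairs, is homotopic into this submanifold.

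Take a free subgroup of rank two that preserves $U$ and $V$, and let $F$ be a pair of pants. Since $U$, $V$ and the universal cover of $N$ are contractible, there is a map of pairs that induces an isomorphism from $\pi_1(F)$ to this subgroup, and whose lift sends the two ends into $U$ and $V$. It is not homotopic into $S$, because $U\neq V$. The component that receives it is not Seifert fibered, since the fundamental group of such a component is elementary. So it is the required $I$-bundle.
\end{proof}

\begin{prop}\label{prop:linked}
If no finitely generated subgroup of $\Gamma$ is windowless, then $\Gamma$ is linked.
\end{prop}
\begin{proof}
We use induction on the positive integer $c(\Gamma)=-\chi(\Gamma\backslash\Omega)$. By a theorem of Thurston, every finitely generated subgroup of a geometrically finite group with $\Omega\neq\emptyset$ is geometrically finite \cite[Proposition 7.1]{Mor84}. So the inductive hypothesis applies to each non-elementary finitely generated subgroup $G$ with $c(G)<c(\Gamma)$.

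Fix a saturated relation, and color each point of $\Omega$ by the class of its component. We must show that there is only one color. We may assume that $\Omega$ is disconnected. We choose walls as follows.

Case (1): some component of $\Omega$ is not simply connected. By the loop theorem, $M$ contains a compressing disk, and we cut along it.

Case (2): all components are simply connected. Since $\Gamma$ is not windowless, Lemma~\ref{lem:window} gives an $I$-bundle $\mathcal W$, and we cut along its frontier. A chamber over $\mathcal W$ meets $\Omega$ in two connected surfaces. Both are preserved by one non-elementary group, so they have the same color.

In both cases, the boundary $A\cap\Omega$ of each wall $A$ is non-empty and has one color. We claim that $\Sigma=Y\cap\Omega$ has one color for every chamber $Y$. The proposition follows from this, because any two chambers are joined by a finite chain of adjacent ones.

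We have proved the claim for chambers over $\mathcal W$. Let $Y$ be any other chamber, with finitely generated stabilizer $G$. Keep the coloring on $\Sigma$, and give all of $B_A$ the color of $A\cap\Omega$. By Lemma~\ref{lem:chamber}, this is a locally constant $G$-equivariant coloring of $\Omega(G)$. If $G$ is elementary, then $\Omega(G)$ is connected, and the claim holds.

Suppose $G$ is non-elementary. Having the same color is a saturated relation on the components of $\Omega(G)$, since a non-elementary subgroup cannot fix two colors. It remains to check that $c(G)<c(\Gamma)$. We have cut $\Gamma\backslash\Omega$ along homotopically non-trivial curves, so all the pieces have $\chi\leq0$. The surface $G\backslash\Sigma$ is a union of some of these pieces, and Lemma~\ref{lem:chamber} attaches to it only surfaces with $\chi\geq0$. In Case (1), at least one disk is attached. In Case (2), the surface $\mathcal W\cap\partial M$, which has $\chi<0$, is omitted. So $c(G)<c(\Gamma)$. By induction $G$ is linked, and the claim follows.
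\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:klein}]
A homeomorphism of the sphere that is conformal on $\Omega$ has finite spherical energy there. So (i) implies (ii), by Weyl's lemma and the fact that $\Lambda$ has zero area. Theorem~\ref{thm:nonrem} shows that (ii) implies (iii). Lemma~\ref{lem:pack} shows that (iii) implies (iv). Proposition~\ref{prop:linked} shows that (iv) implies (v), and Proposition~\ref{prop:sob} shows that (v) implies (i).
\end{proof}

\subsection{Reflection groups}\label{ss:refl}
Let $H$ be the group generated by reflections in a circle packing with nerve $\mathcal G$. It is a free product of groups of order two, one for each vertex. For a set $S$ of vertices, let $H_S$ be the subgroup generated by the corresponding reflections, and let $\Gamma_S$ be its orientation-preserving subgroup. The orientation-preserving subgroup $\Gamma$ of $H$ is torsion-free and geometrically finite. Each face $F$ determines a component $\Omega_F$ of $\Omega$, whose stabilizer in $H$ is generated by the reflections for the vertices of $F$. These components represent the distinct orbits, both for $H$ and for $\Gamma$ (see \cite{LLM22} and \cite[\S 2]{LZ23}).

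\begin{proof}[Proof of Corollary~\ref{cor:refl}]
Note that $\Gamma_S$ is non-elementary exactly when $|S|\geq3$. Also, $\Gamma_S$ and $\Gamma_{S'}$ generate $\Gamma_{S\cup S'}$ if $S\cap S'\neq\emptyset$. Fix a saturated relation. By induction on the number of mergers, the components $\Omega_F$ for the faces in a block with vertex set $S$ lie in one class, and $\Gamma_S$ preserves this class. If one block remains, then $\Gamma$ is linked.

Suppose instead that the procedure stops with at least two blocks, with vertex sets $S_i$. For $F$ in the $i$-th block and $g\in H$, color $g\Omega_F$ by the pair $(i,gH_{S_i})$. This is a well-defined equivariant coloring. The cosets $gH_{S_i}$ span subtrees of the Cayley tree of $H$. Consider two different colors. If their subtrees are disjoint, an element preserving both fixes the nearest pair of vertices, and is trivial. If the subtrees meet, the colors belong to different blocks $i\neq j$. Their common stabilizer is then conjugate to $H_{S_i\cap S_j}$, which is elementary since $|S_i\cap S_j|\leq2$. So the coloring defines a saturated relation with more than one class, and $\Gamma$ is not linked. The corollary now follows from Theorem~\ref{thm:klein}.
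\end{proof}

\end{document}
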